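\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\fe}{\mathfrak e}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{nonumthm}{Theorem}
\newtheorem*{nonumcor}{Corollary}

\begin{document}

\title{CMC Hypersurfaces Condensing to\\ Scalar Curvature Catenaries\\ in Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct embedded spheres and one-ended hypersurfaces of large constant mean curvature in Riemannian manifolds of any dimension at least three, without symmetry assumptions. They are chains of small spheres, and they condense to geodesics of the metric $(s-S)^2g$, where $S$ is the scalar curvature. For shortest such geodesics, and for rays, no non-degeneracy is needed. It follows that such spheres exist for an open dense set of metrics on every closed manifold, and that every asymptotically flat manifold with $S>0$ somewhere contains properly embedded CMC copies of $\R^n$.
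\end{abstract}

\section{Introduction}

\paragraph*{Background.}
Let $(M^{n+1},g)$, $n\ge2$, be a complete connected Riemannian manifold with scalar curvature $S$. A sequence of hypersurfaces of constant mean curvature (CMC) $H\to\infty$ \emph{condenses} to a set if it converges to that set in Hausdorff distance, locally so in the non-compact case.

Ye \cite{ye} found CMC spheres condensing to non-degenerate critical points of $S$, and Pacard and Xu \cite{px} removed the non-degeneracy by a variational reduction. Tubes of cylindrical and of Delaunay type condense to non-degenerate closed geodesics \cite{mptubes,ma1}. Ma \cite{ma2} joined three spheres in asymptotically Schwarzschild manifolds. Min-max theory gives CMC hypersurfaces in great generality \cite{zz,cz,gl}, but does not describe their shape for large $H$.

In Euclidean space an embedded CMC sphere is round, and no properly embedded CMC surface of finite topology in $\R^3$ with $H\neq0$ has exactly one end \cite{meeks}. Butscher and Mazzeo \cite{bm} discovered that $\nabla S$ can remove both obstructions. In certain axially symmetric manifolds they glued spheres of radius $r$ along the axis and obtained CMC surfaces condensing to a segment or a ray. Their proof is written for $n=2$, and they asked which curves arise without symmetry. An analogous construction for a semilinear equation is given in \cite{acw}.

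The closest work to ours is that of Butscher \cite{b}. He identified the equation of the limiting curves. In dimension three he showed that a compact \emph{non-degenerate} network of solutions is a condensation set for some sequence of radii. He left the existence of non-trivial solutions open. We address the following question.

\begin{quote}
{\bf Question:} Which manifolds contain CMC hypersurfaces condensing to an arc or a ray, and is non-degeneracy of the curve needed?
\end{quote}

As in \cite{kap,bm,b}, the mechanism is a balancing condition for the flux of \cite{kks}. Join spheres of radius $r$ with centres $p_k$ by small necks. Let the $k$-th neck have direction $v_k$ and normalized flux $\tau_k$. The $k$-th sphere is in equilibrium when
\[
\tau_{k+1}v_{k+1}-\tau_kv_k=-2r\nabla S(p_k)+O(r^2).
\]
This is the equation of a hanging chain with tension $\tau_k$. In the limit the tension is $V:=s-S$ for a constant $s$, and the unit speed curve $\gamma$ satisfies
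\begin{equation}\label{eq:cat}
\nabla_t(V\dot\gamma)=-\nabla S .
\end{equation}
This is Butscher's equation, and it says that $\gamma$ is a geodesic of $V^2g$.

\paragraph*{Description of the hypersurfaces.}
A \emph{catenary} of level $s$ is a unit speed solution $\gamma:[0,L]\to M$ of \eqref{eq:cat} such that $V>0$ in the interior, while $V=0$ and $\nabla S\ne0$ at both ends. Its \emph{action} is $\int V\,dt$. A \emph{catenary ray} is defined in the same way on $[0,\infty)$. We call a curve \emph{simple} if it is injective. An isolated catenary has an integer \emph{index}, defined in Section \ref{sec:cat}, which is $\pm1$ in the non-degenerate case.

We call $M$ \emph{asymptotically flat} if, outside a compact set, it consists of finitely many exteriors of Euclidean balls on which $|\partial^j(g-\delta)|\le C_j|x|^{-j-\alpha}$ for all $j\geq 0$ and some $\alpha>0$. The mean curvature $H$ is the sum of the principal curvatures.

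\begin{nonumthm}
Let $(M^{n+1},g)$ be complete, with $n\ge2$.
\begin{itemize}
\item[(A)] Let $s$ be a regular value of $S$. Let $\Omega$ be a relatively compact component of $\{S<s\}$ with $\partial\Omega\neq\emptyset$, such that $\bar\Omega/\partial\Omega$ is not simply connected. Then the non-contractible loops of least action based at the collapsed point form a non-empty compact set $K$ of simple catenaries. For every large $N$ there is an embedded CMC sphere $\Sigma_N$ with $N$ necks and mean curvature comparable to $N$. Every subsequence of $(\Sigma_N)$ has a further subsequence condensing to a member of $K$.

\item[(B)] Let $\gamma$ be a simple catenary of length $L$ and non-zero index, and let $\delta>0$. There are $r_0,\delta'>0$ such that, whenever $r<r_0$ and $|2rN-L|<\delta'$, there is an embedded sphere with $N$ necks and $H=n/r$ within Hausdorff distance $\delta$ of $\gamma$.

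\item[(C)] Let $M$ be asymptotically flat, and let $\gamma$ be a simple catenary ray of level $s>0$ which leaves every compact set. For every small $r$ there is a properly embedded hypersurface diffeomorphic to $\R^n$ with $H=n/r$. These hypersurfaces condense to $\gamma$ as $r\to0$.
\end{itemize}
\end{nonumthm}

\begin{nonumcor}
\begin{itemize}
\item[(i)] Let $M$ be closed. Suppose that $\{S\ge s\}$ is disconnected for some regular value $s$, or that $\pi_1(M)\ne0$ and the maximum points of $S$ lie in an embedded ball (for instance, they are finite in number). Then $M$ contains embedded CMC spheres condensing to an arc.
\item[(ii)] On every closed manifold of dimension at least three, an open dense set of metrics has the following property. There is $c>0$ such that, for every large $H$, there are at least $cH$ embedded spheres of mean curvature $H$ and diameter at least $c$.
\item[(iii)] An asymptotically flat manifold with $S>0$ somewhere contains a properly embedded $\R^n$ of mean curvature $H$ for every large $H$.
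\end{itemize}
\end{nonumcor}

In (A) the set $K$ may be degenerate and need not be a manifold. In (C) the ray is subject to no non-degeneracy condition. Part (B) extends the single-arc case of \cite{b} to all dimensions, to all large $H$, and to degenerate curves of non-zero index. We do not treat networks.

With the usual sign of $S$, our chains lie in \emph{sub}level sets of $S$. This agrees with the endpoint condition in \cite{b}, but is opposite to the sign in the hypotheses of \cite{bm}. The examples of \cite{bm} are therefore not literally special cases of ours. We derive the sign below and use no result of either paper.

Some hypothesis on $S$ is needed, as flat tori show. The best one could hope for in the closed case is that it suffices for $S$ to be non-constant. We do not prove this; by (ii), any exceptions form a nowhere dense set. The difficulty is that a min-max curve may touch $\partial\Omega$ and retrace itself, in which case two necks collide.

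The gluing uses weighted spaces with a deficiency space, in the manner of \cite{mpends}. For (A) we seek a critical point of a reduced energy, as in \cite{px}, by a linking argument of classical type \cite{rab}. The new difficulty is that the number of variables tends to infinity and the Hessian of the energy is not controlled. We build a descent vector field from the balancing formula alone, and we treat $r$ as one of the variables.

\section{Preliminary Geometric Calculations}

We work in a region where the injectivity radius is bounded below and the curvature is bounded with all its derivatives. Put $h=2r$ and $g_r=r^{-2}g$. Hypersurfaces are measured in $g_r$, so that the equation to be solved is $H=n$. Curves and $\nabla S$ refer to $g$. Vectors are recorded by their components in orthonormal frames. The symbol $o(1)$ refers to $r\to0$ and is uniform in all other parameters.

\subsection{Geodesic Spheres and Flux}

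Let $\cK(p)$ be the supremum of $|\mathrm{Rm}|+|\nabla\mathrm{Rm}|+|\nabla^2\mathrm{Rm}|$ over the unit $g$-ball about $p$. In $g_r$-normal coordinates, $g_r=\delta+O(r^2\cK|x|^2)$. The classical expansions \cite{gray} read
\[
|\partial B_1(p)|=|\Sph^n|\Big(1-\frac{r^2S(p)}{6(n+1)}+\cdots\Big),\qquad
|B_1(p)|=\frac{|\Sph^n|}{n+1}\Big(1-\frac{r^2S(p)}{6(n+3)}+\cdots\Big).
\]
Put $\fe(p)=|\partial B_1(p)|-n|B_1(p)|$, $\fe_0=|\Sph^n|/(n+1)$ and $\kappa=|\Sph^n|/(2(n+1)(n+3))$. Then, for a $g_r$-unit vector $Y$,
\begin{equation}\label{eq:e}
\begin{gathered}
\fe=\fe_0-\kappa r^2S+O(r^3),\qquad r\partial_r\fe=-2\kappa r^2S+O(r^3),\\
d\fe(Y)=-\kappa r^3\nabla S\cdot Y+O(r^4\cK).
\end{gathered}
\end{equation}

For $Y\in T_pM$ define $X_Y(\exp_px)=\partial_t\exp_{p(t)}(P_tx)|_{t=0}$, where $\dot p(0)=Y$ and $P_t$ is parallel transport. The Jacobi equation gives $X_Y=Y+O(r^2\cK|Y|)$ in $C^2(B_2)$. Since $X_Y$ is the velocity of the family of unit spheres,
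\begin{equation}\label{eq:de}
\int_{\partial B_1}\dv_{\partial B_1}X_Y-n\int_{B_1}\dv X_Y=d\fe(Y).
\end{equation}

Suppose that $\partial\cW=\Sigma\cup Q$, with outward normals $\nu$ and $\nu_Q$, and let $\mathbf n$ be the outward conormal of $\Sigma$. For every vector field $X$ the divergence theorem gives
\begin{equation}\label{eq:flux}
\int_\Sigma(H-n)X\cdot\nu=\int_\Sigma\dv_\Sigma X-n\int_{\cW}\dv X-\Big[\int_{\partial\Sigma}X\cdot\mathbf n-n\int_QX\cdot\nu_Q\Big].
\end{equation}
The bracket is the \emph{flux} of $X$.

\subsection{Delaunay Necks}

Write $x=(x^0,y)\in\R\times\R^n$ and $\rho=|y|$. For small $\eps>0$ put
\[
f=\eps^{n-1}-\eps^n,\qquad b(t)=t+ft^{1-n},\qquad \varphi_\eps(\rho)=\int_\eps^\rho\frac{b\,dt}{\sqrt{1-b^2}} .
\]
The hypersurface $\mathcal N_\eps=\{x^0=\pm\varphi_\eps(\rho),\ \eps\le\rho\le1/4\}$ is smooth, and its mean curvature is $\rho^{1-n}(\rho^{n-1}b)'=n$. The flux of $\partial_0$ through its waist $\{\rho=\eps\}$ is $|\Sph^{n-1}|f$. We have $(\rho^2-\eps^2)/2\le\varphi_\eps\le C\rho$.

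Let $\varphi_0=1-\sqrt{1-\rho^2}$, and define the \emph{gap} $\sigma=2(\varphi_\eps-\varphi_0)(1/4)$. The two sheets of $\mathcal N_\eps$ approximate the unit spheres centred at $(\pm(1+\sigma/2),0)$. Set $\ell=\log(1/\eps)$ if $n=2$, and $\ell=1$ otherwise.

\begin{lemma}\label{lem:neck}
\begin{itemize}
\item[(i)] $\sigma\asymp\eps\ell$ and $d\sigma/d\eps\asymp\ell$. Hence $df/d\sigma\to0$ and $f\,d\sigma/df\to0$ as $\eps\to0$.
\item[(ii)] For $\rho\ge2\eps$, the difference $\varphi_\eps-\varphi_0-\sigma/2$ is a smooth function of $(\rho,f)$. It vanishes at $\rho=1/4$, and its $\rho$-derivative is $O(f\rho^{1-n})$.
\item[(iii)] Nearby necks have rotationally equivariant parametrizations $X$, matching the waists, with $\rho^j|\nabla^j\partial_\sigma X|\le C_j$ for all $j\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (ii) follows from the formula for $\varphi_\eps'$. On compact sets, $\eps^{-1}\mathcal N_\eps$ is a smooth family down to $\eps=0$, where it is the catenoid. Let $\varphi_*$ be the height function of the catenoid. Fix $R\ge2$. For $\rho\ge R\eps$,
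\[
(\partial_\eps\varphi_\eps)(\rho)=\varphi_*(R)-R\varphi_*'(R)+o(1)+\frac{df}{d\eps}\int_{R\eps}^\rho t^{1-n}(1-b^2)^{-3/2}\,dt ,
\]
where $o(1)\to0$ as $\eps\to0$. If $n=2$, the last term at $\rho=1/4$ is comparable to $\ell$. If $n\ge3$ it is positive and bounded, and $\varphi_*(R)-R\varphi_*'(R)\to\varphi_*(\infty)>0$ as $R\to\infty$. This proves (i).

For (iii), move points vertically where $\rho\ge4\eps$, use the rescaled family where $\rho\le2\eps$, and interpolate the tangential velocities in between. The displayed formula and (i) give the bounds.
\end{proof}

\subsection{Catenaries}\label{sec:cat}

With $\xi=V\dot\gamma$, a catenary solves
\begin{equation}\label{eq:sys}
\dot\gamma=\xi/|\xi|,\qquad\nabla_t\xi=-\nabla S,\qquad\xi=0\ \text{at the ends}.
\end{equation}
Conversely, $|\xi|+S$ is constant along any solution of \eqref{eq:sys}. In a parallel frame, $\xi(t)/t$ is the mean of $-\nabla S$ over $[0,t]$. Hence $\dot\gamma$ is Lipschitz up to the ends and $|\xi|\asymp\min(t,L-t)$.

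A curve is the \emph{development} of the components of its velocity in a parallel frame. The framed curve at time $t$ depends in a Lipschitz way on these components, measured in $L^1[0,t]$. Gronwall's inequality, applied to $\xi(t)/t$, shows that a catenary is determined by its initial point. In particular its two endpoints are distinct, since otherwise it would reverse direction at its midpoint.

To define the index, parametrize by $t\in[-1,1]$ and fix a frame field near the midpoint. Take a point $p$ there, and a nowhere vanishing $\zeta\in C^0[-1,0]\oplus C^0[0,1]$ with values in $\R^{n+1}$. Develop $\frac L2\zeta/|\zeta|$ from $p$ at $t=0$, and let $G(t)$ be the components of $\nabla S$ along the resulting curve. Set
\[
\mathcal T\zeta(t)=\frac{-1}{1+t}\int_{-1}^tG\quad(t\le0),\qquad
\mathcal T\zeta(t)=\frac1{1-t}\int_t^1G\quad(t\ge0),
\]
and
\[
\Phi(p,\zeta)=\Big(\int_{-1}^1G,\ \zeta-\mathcal T\zeta\Big).
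\]
The zeros of $\Phi$ are the catenaries of length $L$, with $\xi=\frac L2(1-|t|)\zeta$. The functions $\mathcal T\zeta$ are uniformly Lipschitz, so $\Phi$ is a compact perturbation of the identity. The \emph{index} of an isolated zero is its Leray--Schauder index. A zero is \emph{non-degenerate} if $d\Phi$ is injective there, and therefore invertible.

\begin{lemma}\label{lem:K}
In the setting of (A), the least action $A_*$ is positive and is attained. The minimizers are simple catenaries, and they form a compact set $K$.
\end{lemma}

\begin{proof}
With the distance induced by $V^2g$, the quotient $\bar\Omega/\partial\Omega$ is a compact length space homeomorphic to a finite polyhedron. Uniformly close loops are therefore homotopic, so $A_*>0$, and minimizers exist by the Arzel\`a--Ascoli theorem. A minimizer meets the base point only at its ends, for otherwise one of its two factors would be shorter and non-contractible. In between it solves \eqref{eq:cat}.

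Near $\partial\Omega$ the vector $\nabla_t\xi=-\nabla S$ is bounded away from zero. Hence there are $t_0,V_0>0$ such that $V=|\xi|$ cannot stay below $V_0$ for a time $t_0$. Since $V$ is Lipschitz, the action bounds the $g$-length. Thus minimizers are catenaries of bounded length.

A limit of minimizers is a minimizer. Along it $\nabla_t\xi=-\nabla S$ and $|\xi|=V$, so it cannot rest on $\partial\Omega$. This gives compactness, with uniform constants in the bounds for $\dot\gamma$ and $\xi$ stated above.

Suppose that a minimizer has the form $\gamma_1\gamma_2\gamma_3$ with $\gamma_2$ a closed loop. The shorter loop $\gamma_1\gamma_3$ is contractible. So $\gamma_1\gamma_2\gamma_1^{-1}$ and $\gamma_3^{-1}\gamma_2\gamma_3$ are both non-contractible, and one of them has action at most $A_*$. That one is a catenary with equal endpoints, which is impossible.
\end{proof}

\section{The Approximate Solutions}\label{sec:approx}

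A \emph{configuration} $q$ consists of the radius $r$, centres $p_0,\dots,p_N$, and offsets $m_k^-\in T_{p_{k-1}}M$ and $m_k^+\in T_{p_k}M$ for $1\le k\le N$. Put $a_k^\pm=\exp m_k^\pm$, and define $\sigma_k$ by
\[
\mathrm{dist}_{g_r}(a_k^-,a_k^+)=2+\sigma_k .
\]
A small positive gap $\sigma_k$ determines $\eps_k$, $f_k$ and the \emph{tension}
\[
\tau_k=\frac{2|\Sph^{n-1}|f_k}{\kappa r^2},\qquad \tau_0=\tau_{N+1}=0 .
\]
Let $v_k$ be the direction of the geodesic from $p_{k-1}$ to $p_k$, and $e_k$ that from $a_k^-$ to $a_k^+$. Vectors at different points are compared by parallel transport along the chain.

Fix a large constant $C_0$. We call $q$ \emph{admissible} if, for all relevant $k$,
\[
|m_k^\pm|\le r^{3/2},\qquad r/C_0\le\tau_k\le C_0,\qquad\angle(v_k,v_{k+1})\le\pi/3 .
\]
Then $cr^3\le f_k\le Cr^2$ and $\eps_k\ge cr^3$. Constants may depend on $C_0$, but not on $r$, $N$ or $q$.

\paragraph*{Step 1.} Take normal coordinates at the midpoint of $a_k^-a_k^+$, with the $x^0$-axis along $e_k$. Place $\mathcal N_{\eps_k}$ in this chart.

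\paragraph*{Step 2.} Take polar normal coordinates at a centre $p_k$, with angular variable $\theta\in\Sph^n$. Let $v$ point to a neighbouring centre, and let $m$ be the corresponding offset. Over $1/20\le|\theta-v|\le1/5$, the adjacent sheet of the neck is a radial graph $1+U(\theta)$. By Lemma \ref{lem:neck}(ii),
\begin{equation}\label{eq:U}
U=m\cdot\theta+O(|m|^2+f+r^2)
\end{equation}
in every $C^j$ norm. Let $\chi$ be a fixed cut-off function of $|\theta-v|$, equal to $1$ below $1/10$ and to $0$ above $1/6$. Join the neck to the unit geodesic sphere by the graph of $1+\chi U$. Doing this at every neck produces an immersed sphere $\tilde\Sigma(q)$.

Let $\eta_k(\theta)\ge0$ be a product of fixed cut-off functions of the distances $|\theta-v|$. It vanishes within $1/4$ of the neck directions and equals $1$ beyond $1/3$. Write $\mathcal L_0=\Delta_{\Sph^n}+n$. For collections of vectors $\lambda=(\lambda_k)$ and $\beta=(\beta_k^\pm)$ define functions on $\tilde\Sigma$ by
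\[
\phi(\lambda)=\sum_k\eta_k\,\lambda_k\cdot\theta,\qquad\psi(\beta)=\sum_{k,\pm}\mathcal L_0(\chi\,\beta_k^\pm\cdot\theta).
\]
The second function is supported in the interpolation annuli. Collections of vectors carry the maximum norm.

\paragraph*{Step 3.} For a variation of $q$, put $D=\dot r/r$ and
\[
|\dot q|=|D|+\max_k\big(|\dot p_k|_g+|\dot m_k^\pm|+|\dot\sigma_k|+|\dot v_k|\big),
\]
where the derivatives of vectors are covariant. In the charts above, the metric coefficients vary at the rate $O(r^2|x|^2|\dot q|)$. Each transition map is a Euclidean motion, varying at the rate $O(|\dot q|)$, plus a remainder of size $O(r^2)$, varying at the rate $O(r^2|\dot q|)$.

We identify nearby hypersurfaces $\tilde\Sigma(q)$ as follows. On the necks we use Lemma \ref{lem:neck}(iii). Near the support of $\eta_k$ we use the variable $\theta$, in a frame parallel along $p_k(t)$. In between we interpolate. In each chart the velocity of the parametrization then satisfies
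\begin{equation}\label{eq:vel}
\rho^j|\nabla^j\dot X|\le C_j|\dot q| .
\end{equation}

\section{Function Spaces and Norms}

Extend $\rho$ from the necks to a smooth function on $\tilde\Sigma$ which is comparable to $1$ away from them. Around each point $x$, a patch of size comparable to $\rho(x)$ has uniformly bounded geometry after rescaling by $1/\rho(x)$. Define $\|u\|_{j,\mu}$ as the supremum over $x$ of $\rho(x)^{-\mu}$ times the $C^{j,1/2}$ norm of $u$ on the rescaled patch.

We impose two sets of side conditions on $u$.
\begin{itemize}
\item[(S1)] $\int_{\Sph^n}u\,\eta_k\,\theta\,d\theta=0$ for every $k$.
\item[(S2)] On every waist, $u$ and its derivative along the profile curve are orthogonal to the spherical harmonics of degrees $0$ and $1$ on $\Sph^{n-1}$.
\end{itemize}
There are $n+1$ conditions for each sphere and $2(n+1)$ for each neck. This equals the number of components of $(\lambda,\beta)$. The identifications of Step 3 preserve (S2).

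\section{Estimates of the Mean Curvature of the Approximate Solutions}

\begin{prop}\label{prop:err}
The error $\mathcal E=H[\tilde\Sigma]-n+\psi(m)$ satisfies $\|\mathcal E\|_{0,0}\le Cr^2$ and $\|\dot{\mathcal E}\|_{0,0}=o(1)|\dot q|$.
\end{prop}

\begin{proof}
On a neck the Euclidean mean curvature is $n$, and $|x|\le C\rho$. On a rescaled patch the metric is $\delta+O(r^2\rho^2)$, so $\mathcal E=O(r^2\rho)$. By \eqref{eq:vel} the rescaled patch moves at the rate $O(|\dot q|/\rho)$, so $\dot{\mathcal E}=O(r^2|\dot q|)$.

Elsewhere $H=n-\mathcal L_0(\chi U)+O(\|U\|_{C^2}^2+r^2)$. The term $\psi(m)$ cancels the contribution of $m\cdot\theta$ in \eqref{eq:U}. What remains depends smoothly on $m$, $f$, the directions and the chart data, and is $O(|m|^2+f+r^2)$. Its derivative is $O(|m|+|df/d\sigma|+r^2)|\dot q|$, which is $o(1)|\dot q|$ by Lemma \ref{lem:neck}(i).
\end{proof}

\section{The Solution up to Finite-Dimensional Error}

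\subsection{Strategy}

Let $\mathcal H(u)$ be the mean curvature of the normal graph of $u$ over $\tilde\Sigma$. Write $\mathcal H(u)=H[\tilde\Sigma]-\mathcal Lu+\mathcal Q(u)$, where $\mathcal L$ is the Jacobi operator. We solve
\begin{equation}\label{eq:proj}
\mathcal H(u)-n=\phi(\lambda)+\psi(\beta-m),
\end{equation}
which is equivalent to
\begin{equation}\label{eq:fix}
\mathcal Lu+\phi(\lambda)+\psi(\beta)=\mathcal E+\mathcal Q(u).
\end{equation}
We then choose the offsets so that $m=\beta$. The vectors $\lambda_k$ are removed in Section \ref{sec:fd}.

\subsection{The Linear Analysis}

\begin{prop}\label{prop:lin}
Fix $\mu\in(1,2)$. For small $r$ and every $F\in C^{0,1/2}(\tilde\Sigma)$, the equation $\mathcal Lu+\phi(\lambda)+\psi(\beta)=F$ has a unique solution satisfying (S1) and (S2). Moreover
\[
\|u\|_{2,\mu}+|\lambda|+|\beta|\le C\|F\|_{0,\mu-2}.
\]
\end{prop}

\begin{proof}
The problem has Fredholm index zero, so it suffices to prove the estimate. Suppose that it fails. By Schauder estimates there is then a sequence with $r\to0$, $\|F\|_{0,\mu-2}\to0$ and $\sup\rho^{-\mu}|u|+|\lambda|+|\beta|=1$.

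\emph{Step 1.} Along any sequence of spheres, a subsequence converges to a solution of $\mathcal L_0u+\phi(\lambda)+\psi(\beta)=0$ on $\Sph^n$ minus one or two points, with $|u|\le C\rho^\mu$. The singularities are removable. Since $\mu>1$, the function $u$ and its gradient vanish at the punctures.

The function $\hat u=u+\sum\chi\,\beta^\pm\cdot\theta$ satisfies $\mathcal L_0\hat u=-\eta\,\lambda\cdot\theta$. Pairing with $\lambda\cdot\theta$ gives $\lambda=0$, so $\hat u$ is linear in $\theta$. Since $\chi\eta=0$, condition (S1) gives $\hat u=0$. The $1$-jets at the punctures now give $\beta^\pm=0$, and hence $u=0$.

Therefore $|\lambda|+|\beta|\to0$, and $\sup\rho^{-\mu}|u|$ is attained at points where $\rho\to0$. We rescale about these points.

\emph{Step 2.} If $\rho/\eps\to\infty$, the limit is a non-zero harmonic function on $\R^n\setminus\{0\}$ bounded by $|y|^\mu$. No such function exists for $1<\mu<2$.

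\emph{Step 3.} Otherwise the limit is a non-zero Jacobi field on the catenoid which is bounded by $C\rho^\mu$ and satisfies (S2). Its components of degrees $0$ and $1$ solve ordinary differential equations with zero Cauchy data, so they vanish.

At each end, a component $u_j$ of degree $j\ge2$ behaves like $\rho^j$ or $\rho^{2-n-j}$, and the first alternative is excluded. Horizontal translations give the positive solution $\rho^{1-n}$ of the equation of degree one. The quotient $u_j/\rho^{1-n}$ tends to zero at both ends. It solves an equation whose zeroth order coefficient is $(n-1-j(j+n-2))\rho^{-2}<0$. By the maximum principle $u_j=0$, which is a contradiction.
\end{proof}

\subsection{The Fixed-Point Argument}

\begin{prop}\label{prop:sol}
There is $C_2$ such that, for small $r$ and every admissible $q$, equation \eqref{eq:proj} has a unique solution satisfying (S1), (S2) and
\[
\|u\|_{2,7/4}+|\lambda|+|\beta|\le C_2r^2.
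\]
It depends smoothly on $q$, and $\|\dot u\|_{2,5/4}+|\dot\lambda|+|\dot\beta|=o(1)|\dot q|$.
\end{prop}

\begin{proof}
On a rescaled patch, $\rho\,\mathcal H(u)$ is a smooth function of the $2$-jet of $u/\rho$, of the parametrization and of the metric, with uniform bounds. Hence, for small $u$ and $u'$,
\[
\|\mathcal Q(u)-\mathcal Q(u')\|_{0,\mu-2}\le C(\|u\|_{2,1}+\|u'\|_{2,1})\|u-u'\|_{2,\mu}.
\]
By Propositions \ref{prop:err} and \ref{prop:lin} with $\mu=7/4$, the contraction principle solves \eqref{eq:fix}. The implicit function theorem gives smooth dependence on $q$.

Now differentiate \eqref{eq:fix}. The expression $\mathcal H(u)-H[\tilde\Sigma]$ vanishes at $u=0$. By \eqref{eq:vel}, its derivative in $q$ at fixed $u$ is bounded in the scaled H\"older norm by
\[
C\rho^{-1}\cdot\rho^{-1}|\dot q|\cdot r^2\rho^{3/4}\le Cr^{1/2}\rho^{-3/4}|\dot q|,
\]
since $\rho\ge cr^3$. The variations of $\phi$ and $\psi$ contribute $O(r^2|\dot q|)$. The function $\dot u$ satisfies (S2). It satisfies (S1) after subtracting a term $\phi(\lambda')$ with $\lambda'=O(r^2|\dot q|)$. The term $d\mathcal Q(u)\dot u$ can be absorbed. The estimate now follows from Proposition \ref{prop:err} and from Proposition \ref{prop:lin} with $\mu=5/4$.
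\end{proof}

Denote the resulting hypersurface by $\Sigma(q)$. We call $q$ \emph{matched} if $m=\beta$.

\begin{lemma}\label{lem:match}
For small $r$ the following hold.
\begin{itemize}
\item[(i)] The matched configurations form a manifold with local coordinates $(r,p_0,\dots,p_N)$. Along it, $|\dot m|=o(1)|\dot q|$.
\item[(ii)] Suppose $Nr\le C$. Prescribe one centre, a frame there, and vectors $\xi_k\in\R^{n+1}$ with $r/C_0\le|\xi_k|\le C_0$ and $\angle(\xi_k,\xi_{k+1})\le\pi/4$. Then there is a matched configuration with $\tau_ke_k=\xi_k$ in the parallel frame. It depends continuously on the data. Its centres lie within $o(1)$ of the development of the directions $\xi_k/|\xi_k|$ with step $h$.
\item[(iii)] If $\mathrm{dist}_{g_r}(p_j,p_k)\ge5/2$ whenever $|j-k|\ge2$, then $\Sigma(q)$ is embedded.
\end{itemize}
\end{lemma}

\begin{proof}
(i) When $r$ and the centres are fixed, $|\dot q|\le C|\dot m|$. Thus $\partial\beta/\partial m=o(1)$, and the implicit function theorem applies.

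(ii) The data and the offsets determine the broken geodesic $p_0a_1^-a_1^+p_1\cdots$. Varying $m$ moves each framed centre at the rate $O(Nr|\dot m|)$, measured in $g$. So again $|\dot q|\le C|\dot m|$, and $m\mapsto\beta$ is a contraction of $\{|m|\le r^{3/2}\}$. The last assertion holds because $r\sum(\sigma_k+|m_k^\pm|)=o(1)$.

(iii) Cut $\Sigma(q)$ along the waists. Each piece is embedded and lies in $B_{1+o(1)}(p_k)$. So only adjacent pieces can meet, and only inside their common neck. Where $\rho\le2\eps$, the rescaled neck is $C^1$-close to the catenoid. Where $\rho\ge2\eps$, the two sheets are at distance at least $c\rho^2$, while $|u|\le Cr^2\rho^{7/4}=o(\rho^2)$.
\end{proof}

The hypothesis of (iii) holds if the centres follow a simple $C^1$ arc closely enough, and each $v_k$ makes an angle at most $\pi/4$ with its tangent. This is uniform over compact families of arcs.

\section{Solving the Finite-Dimensional Problem}\label{sec:fd}

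\subsection{The Balancing Formula}

Span each waist of $\Sigma(q)$ by a cone in its neck chart. This divides $\Sigma(q)$ into pieces $\Sigma_k$, which together with the cones bound regions $\cW_k$. Define vectors $\Lambda_k$ by
\[
\Lambda_k\cdot Y=\frac2{\kappa r^2}\int_{\Sigma_k}(H-n)X_Y\cdot\nu .
\]
If $q$ is matched, then $H-n=\eta_k\lambda_k\cdot\theta$ on $\Sigma_k$, and so $|\lambda_k|\asymp r^2|\Lambda_k|$. In that case $\Sigma_k$ has constant mean curvature exactly when $\Lambda_k=0$.

\begin{prop}\label{prop:bal}
Let $q$ be admissible with $|m|\le C_2r^2$. There are vectors $F_k=\tau_k(v_k+O(r^2))$, with $F_0=F_{N+1}=0$, such that
\begin{equation}\label{eq:bal}
\Lambda_k=F_k-F_{k+1}-h\nabla S(p_k)+O(r^2\cK(p_k)).
\end{equation}
Moreover, if $x$ is the radial vector field at $p_k$, then
\begin{gather}
|\Sigma_k|-n|\cW_k|=\fe_0-\kappa r^2S(p_k)+o(r^2),\label{eq:en}\\
\int_{\Sigma_k}(H-n)\,x\cdot\nu-n|\Sigma_k|+n(n+1)|\cW_k|=-\frac{\kappa r^2}2\big(4S(p_k)+\tau_k+\tau_{k+1}+o(1)\big).\label{eq:dil}
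\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1.} Remove from $\Sigma_k$ the parts where $\rho\le3\eps$. What remains is a radial graph $1+U$ over $\Sph^n$ minus at most two small discs. The removed parts and the discs have area $O(\eps^n)=o(r^2)$. The part of $\cW_k$ not lying under the graph has volume of the same order.

By Lemma \ref{lem:neck}(ii) and Proposition \ref{prop:sol}, $|\nabla U|\le C(r^2+f\rho^{1-n})$, and $U=O(r^2)$ away from the necks. Hence
\[
\|U\|_{W^{1,1}}=O(r^2),\qquad\|U\|_{W^{1,2}}^2=O(r^4+f\eps\ell)=o(r^2).
\]
In polar coordinates, the integrand of $|\Sigma_k|-n|\cW_k|$ differs from its value at $U=0$ by $O(r^2|U|+U^2+|\nabla U|^2)$. Together with \eqref{eq:e}, this proves \eqref{eq:en}.

The $W^{1,1}$ bound has a second consequence. If a function of the point and the tangent plane is integrated over $\partial B_1$ instead of $\Sigma_k$, the error is $O(r^2)$ times its $C^1$ norm. The same holds for $B_1$ and $\cW_k$.

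\emph{Step 2.} Let $\frac12\kappa r^2F_k\cdot Y$ be the flux through the $k$-th waist of the constant field $Y$ in the neck chart, oriented towards $p_k$. For the exact Euclidean neck, $F_k=\tau_ke_k$. At the scale of the waist the perturbation has relative size $O(r^2)$. Also $e_k=v_k+O(r^2)$, so $F_k$ has the stated form.

Apply \eqref{eq:flux} to $X_Y$ with $|Y|=1$. On the waists, $X_Y$ differs from the constant field by $O(r^2\cK)$. So the flux term is $\frac12\kappa r^2(F_{k+1}-F_k)\cdot Y+O(r^4\cK)$. The two divergences are $O(r^2\cK)$ in $C^1$. By Step 1 and \eqref{eq:de}, they contribute $d\fe(Y)+O(r^4\cK)$. Now \eqref{eq:e} gives \eqref{eq:bal}.

\emph{Step 3.} Apply \eqref{eq:flux} to $x$. The functions $\dv_\Sigma x-n$ and $\dv x-(n+1)$ are $O(r^2)$ in $C^1$. On the geodesic sphere and ball they contribute exactly $r\partial_r\fe$, and Step 1 bounds the error by $O(r^4)$. On a waist, $x$ is within $o(1)$ of the outward axis. So the flux is $|\Sph^{n-1}|(f_k+f_{k+1})(1+o(1))$. This proves \eqref{eq:dil}.
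\end{proof}

Put $k_*=\lfloor(N+1)/2\rfloor$ and $w_k=h\min(k,N+1-k)$. The load carried by the $k$-th neck is
\[
\Xi_k=-\sum_{j<k}h\nabla S(p_j)\quad(k\le k_*),\qquad\Xi_k=\sum_{j\ge k}h\nabla S(p_j)\quad(k>k_*).
\]

\subsection{The Reduced Energy}

Fix $s$ and $N$. On the manifold of matched configurations with $Nr\le C$, define
\[
E=\frac2{\kappa r}\sum_{k=0}^N\big(|\Sigma_k|-n|\cW_k|-\fe_0\big)+(N+1)hs .
\]
By \eqref{eq:en},
\begin{equation}\label{eq:E}
E=\sum_khV(p_k)+o(1).
\end{equation}

By Lemma \ref{lem:match}(i), a tangent vector is given by $D=\dot r/r$ and the velocities $Y_k=\dot p_k$, measured in $g$. We describe it by $Z=(Y_*,D,\omega)$, where
\[
Y_*=Y_{k_*},\qquad Y_k-Y_{k-1}=h(\omega_k+Dv_k).
\]
Set $\|Z\|_\infty=|Y_*|+|D|+\max|\omega_k|$ and $\|Z\|_1=|Y_*|+|D|+\sum hw_k|\omega_k|$. The first variation of distance, the Jacobi equation and Lemma \ref{lem:match}(i) give
\begin{equation}\label{eq:kin}
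|\dot q|\le C\|Z\|_\infty,\qquad\dot\sigma_k=2\omega_k\cdot v_k+o(1)\|Z\|_\infty,\qquad\dot v_k=\omega_k^\perp+o(1)\|Z\|_\infty .
\end{equation}
Here $\perp$ denotes the component orthogonal to $v_k$.

\begin{prop}\label{prop:dE}
If $q$ is a critical point of $E$, then $\Sigma(q)$ has constant mean curvature. At any matched $q$,
\[
dE(Z)=\mathcal F\cdot Y_*+\mathcal GD+\sum_kh(\tau_kv_k-\Xi_k)\cdot\omega_k+o(1)\|Z\|_1,
\]
where $\mathcal F=-\sum_kh\nabla S(p_k)$ and $\mathcal G=\sum_{k\ge1}h\big(V(p_k)-\Xi_k\cdot v_k\big)$.
\end{prop}

\begin{proof}
The variation of $\sum(|\Sigma_k|-n|\cW_k|)$ has two parts. One is the integral of $H-n$ against the normal velocity. The other is $D\sum(-n|\Sigma_k|+n(n+1)|\cW_k|)$, and comes from the change in $g_r$.

The function $H-n$ is supported where some $\eta_k\ne0$. There the velocity is $r^{-1}X_{Y_k}+Dx+\dot u\,x/|x|$. Using \eqref{eq:en} and \eqref{eq:dil}, we obtain
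\begin{equation}\label{eq:dE}
dE(Z)=\sum_k\Lambda_k\cdot Y_k+D\sum_kh\big(V(p_k)-\tau_k\big)+o(1)|D|+\sum_kR_k,
\end{equation}
where
\[
R_k=\frac2{\kappa r}\int_{\Sph^n}\eta_k\,(\lambda_k\cdot\theta)\,\dot u\,(1+O(r^2))\,d\theta .
\]
Differentiating (S1) gives $\int\dot u\,\eta_k\theta=-\int u\,\dot\eta_k\theta$. By Proposition \ref{prop:sol}, therefore,
\[
|R_k|\le Cr|\lambda_k|\big(|\dot v_k|+|\dot v_{k+1}|+o(1)|\dot q|\big).
\]

Take $D=0$ and $Y_k=r\Lambda_k/|\Lambda_k|$, with $Y_k=0$ when $\Lambda_k=0$. Then $|\dot q|\le C$, and $dE(Z)\ge r(1-Cr^2)\sum|\Lambda_k|$. This proves the first assertion.

For general $Z$, the bound $|\lambda_k|\le Cr^2$ and \eqref{eq:kin} give
\[
\sum|R_k|\le Cr^3\sum|\omega_k|+o(r^2)\|Z\|_\infty=o(1)\|Z\|_1,
\]
because $hw_k\ge h^2$. Now insert \eqref{eq:bal} into \eqref{eq:dE}, replacing $F_k$ by $\tau_kv_k$. The error is $O(r^2)\sum|Y_k|$. This is $O(r)\|Z\|_1$, since $\omega_k$ displaces only $w_k/h$ of the centres. Summation by parts gives
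\begin{align*}
\sum(\tau_kv_k-\tau_{k+1}v_{k+1})\cdot Y_k&=\sum h\tau_k(v_k\cdot\omega_k+D),\\
-\sum h\nabla S(p_k)\cdot Y_k&=\mathcal F\cdot Y_*-\sum h\,\Xi_k\cdot(\omega_k+Dv_k),
\end{align*}
and the formula follows.
\end{proof}

\subsection{Proof of the Main Theorem}

\paragraph*{The shortest catenaries.} We prove (A). Let $K$ and $A_*$ be as in Lemma \ref{lem:K}. For $\gamma\in K$ of length $L_\gamma$, put $t_k=kL_\gamma/N$. Define
\[
\Delta(q)=\min_{\gamma\in K}\Big(|Nh-L_\gamma|+\max_k\mathrm{dist}_g(p_k,\gamma(t_k))\Big).
\]
Fix a small $\delta>0$. The integer $N$ will be chosen last, and large.

\emph{Step 1: the domain.} Suppose that $\Delta(q)\le\delta$, and let $\gamma$ attain the minimum. Write $\hat\Xi_k=\Xi_k/|\Xi_k|$. Comparing the sums $\Xi_k$ with \eqref{eq:sys} gives
\[
|\Xi_k|\asymp w_k,\qquad\hat\Xi_k=\dot\gamma(t_k)+O(\delta),\qquad|\Xi_k|=V(p_k)+O(\delta).
\]
Write $p_k=\exp_{\gamma(t_k)}y_k$. Then $hv_k=h\dot\gamma(t_k)+y_k-y_{k-1}+O(h\delta)$. Pair this with $\dot\gamma(t_k)$ and sum by parts, using that $\dot\gamma$ is Lipschitz. The result is $\sum h(1-v_k\cdot\dot\gamma(t_k))\le C\delta$. Consequently
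\begin{equation}\label{eq:small}
\sum_kh|v_k-\hat\Xi_k|+|\mathcal F|+|\mathcal G|\le C\sqrt\delta .
\end{equation}

Choose $C_1\ge2$, depending only on $K$, such that $4w_k/C_1\le|\Xi_k|\le C_1w_k/2$. Let $\mathcal C$ be the set of matched configurations with $\Delta\le\delta$ and
\begin{equation}\label{eq:con}
v_k\cdot\hat\Xi_k\ge\cos(\pi/8),\qquad w_k/C_1\le\tau_k\le C_1w_k\qquad(1\le k\le N).
\end{equation}
If $C_0$ is large, $\mathcal C$ is compact and lies in the interior of the admissible set. By Lemma \ref{lem:match}(iii), $\Sigma(q)$ is embedded for every $q\in\mathcal C$. It suffices to find a critical point of $E$ in $\mathcal C$ for all large $N$, and then to let $\delta\to0$ by a diagonal argument.

\emph{Step 2: a descent direction.} For small $\vartheta>0$ define $Z^\vartheta$ at $q\in\mathcal C$ by the following rules, in which each quantity is zero when the stated condition fails.
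\begin{itemize}
\item $Y_*=-\mathcal F$ if $|\mathcal F|\ge\vartheta$, and $D=-\mathcal G$ if $|\mathcal G|\ge\vartheta$.
\item $\omega_k^\perp=\hat\Xi_k^\perp$ if $|\hat\Xi_k^\perp|\ge\vartheta$.
\item $\omega_k\cdot v_k=-\vartheta$ if $\tau_k=C_1w_k$, and $\omega_k\cdot v_k=\vartheta$ if $\tau_k=w_k/C_1$.
\end{itemize}
Every main term in Proposition \ref{prop:dE} is then non-positive. By the choice of $C_1$, for large $N$,
\begin{equation}\label{eq:desc}
dE(Z^\vartheta)\le-c\vartheta\|Z^\vartheta\|_1,\qquad\|Z^\vartheta\|_\infty\le C .
\end{equation}

Suppose that equality holds in one of the constraints \eqref{eq:con}. Then $Z^\vartheta\ne0$, and we claim that it points strictly inwards.

By \eqref{eq:small}, $\max|Y_k|+|D|\le C(\sqrt\delta+\vartheta)$, and the derivative of $\hat\Xi_k$ obeys the same bound. At an active direction constraint, \eqref{eq:kin} shows that the derivative of $v_k\cdot\hat\Xi_k$ is at least
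\[
\sin^2(\pi/8)-C(\sqrt\delta+\vartheta)-o(1)>0 .
\]
At an active tension constraint, $\dot\sigma_k=\mp2\vartheta+o(1)$, with the inward sign. The corresponding bound on $\sigma_k$ depends only on $r$, and moves at the rate $o(1)$ by Lemma \ref{lem:neck}(i). This proves the claim.

\emph{Step 3: descent away from $K$.} There are $\vartheta,\delta_1>0$ such that, for all large $N$, we have $\|Z^\vartheta\|_1\ge\delta_1$ on the closed set
\[
\mathcal A=\{q\in\mathcal C:\ \Delta(q)\ge\delta/2,\ |E(q)-A_*|\le\delta_1\}.
\]
Otherwise there is a sequence of counterexamples with $\vartheta,\delta_1\to0$ and $N\to\infty$. Along it, $\mathcal F$, $\mathcal G$ and $\sum hw_k|v_k-\hat\Xi_k|$ tend to zero.

A subsequence of the polygons $p_0\cdots p_N$ converges to a curve $\gamma'$. The vectors $\Xi_k$ converge to a field $\xi$, which is continuous at the midpoint because $\mathcal F\to0$. The pair $(\gamma',\xi)$ solves \eqref{eq:sys}. So $|\xi|-V$ is constant, and it is zero because $\mathcal G\to0$. Thus $\gamma'$ is a catenary of level $s$. By \eqref{eq:E} its action is $A_*$. It is non-contractible because it is close to $K$. Hence $\gamma'\in K$, which contradicts $\Delta\ge\delta/2$.

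\emph{Step 4: the linking sets.} Suppose that $q\in\mathcal C$ and $V(p_0)=V(p_N)=0$. By \eqref{eq:con}, $V$ increases along the polygon as it leaves either end. Away from the ends, $V>0$ because the polygon is close to $K$. So the polygon is a non-contractible loop in $\bar\Omega/\partial\Omega$, and \eqref{eq:E} gives
\begin{equation}\label{eq:low}
E(q)\ge A_*-o(1).
\end{equation}

Next fix $\gamma\in K$, of length $L$, and extend it by geodesics beyond its ends. For $z\in[-a,a]^2$, consider its restriction to $[-z_1,L+z_2]$, and put $h=(L+z_1+z_2)/N$. Apply Lemma \ref{lem:match}(ii), starting from $\gamma(-z_1)$, with $\xi_k=w_k\dot\gamma(-z_1+kh)$.

For small $a$ and large $N$, this gives a continuous map $z\mapsto q_z\in\mathcal C$ with
\[
\Delta(q_z)\le\delta/4,\qquad E(q_z)\le A_*-c|z|^2+o(1).
\]
The second inequality holds because $V$ changes sign transversally at both ends of $\gamma$. For the same reason, the map $z\mapsto(V(p_0),V(p_N))$ has degree $\pm1$ about $0$ on the boundary of the square.

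\emph{Step 5: deformation.} Suppose that $E$ has no critical point in $\mathcal C$. At each point of $\mathcal A$, and at each point with an active constraint, choose the vector $Z^\vartheta$. At all other points choose any vector on which $dE<0$. Extend these vectors locally and patch them by a partition of unity. We obtain a smooth vector field with the following properties.
\begin{itemize}
\item It strictly decreases $E$ on $\mathcal C$.
\item It points strictly inwards at every active constraint \eqref{eq:con}.
\item On $\mathcal A$ it satisfies $dE\le-c\vartheta\delta_1$ and $\|Z\|_\infty\le C$.
\end{itemize}
A trajectory that crosses $\mathcal A$ from $\Delta=\delta/2$ to $\Delta=\delta$ therefore loses an amount of energy bounded below independently of $N$. Choose $\delta_2>0$, independent of $N$, so that $3\delta_2$ is less than this amount, less than $\delta_1$, and less than the constant $ca^2$ of Step 4.

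Multiply the field by a cut-off function of $E$ which is $0$ for $E\le A_*-2\delta_2$ and $1$ for $E\ge A_*-\delta_2$. Flow the family $q_z$. For large $N$ it starts below $A_*+\delta_2$, so it never reaches $\Delta=\delta$ and remains in $\mathcal C$. Its boundary does not move. Since $\mathcal C$ is compact, after a finite time the whole family lies in $\{E\le A_*-\delta_2\}$.

By the degree computation, some member of the deformed family has $V(p_0)=V(p_N)=0$. This contradicts \eqref{eq:low} for large $N$, and proves (A). \hfill\qedsymbol

\paragraph*{Catenaries of non-zero index.} We prove (B). Let $\mathcal B$ be a small closed ball about the given zero of $\Phi$ which contains no other zero. Put $t_k=-1+(2k-1)/N$. For $(p,\zeta)\in\mathcal B$, apply Lemma \ref{lem:match}(ii) with $p_{k_*}=p$ and $\xi_k=w_k\zeta(t_k)$. Set
\[
\Xi_k'=\xi_k+\sum_{j<k}\Lambda_j\quad(k\le k_*),\qquad\Xi_k'=\xi_k-\sum_{j\ge k}\Lambda_j\quad(k>k_*).
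\]
By \eqref{eq:bal}, $\Xi_k'=\Xi_k+O(r)w_k$. On each half of $[-1,1]$, let $\mathcal T_r\zeta$ interpolate the values $\Xi_k'/w_k$ linearly between the nodes $t_k$, and be constant beyond the extreme nodes. Define
\[
\Phi_r(p,\zeta)=\Big(-\frac2{Nh}\sum_j\Lambda_j,\ \zeta-\mathcal T_r\zeta\Big).
\]
This is a continuous finite rank perturbation of the identity. At a zero of $\Phi_r$, all $\Lambda_j$ vanish.

The functions $\mathcal T_r\zeta$ lie within $O(r)$ of a fixed bounded set of Lipschitz functions. Also $\Phi_r\to\Phi$ along convergent sequences in $\mathcal B$, as $r\to0$ and $Nh\to L$. So if the linear homotopies from $\Phi$ to $\Phi_r$ had zeros on $\partial\mathcal B$ along such a sequence of $(r,N)$, a subsequence of these zeros would converge to a zero of $\Phi$ on $\partial\mathcal B$.

Hence, for small $r$ and small $|Nh-L|$, the map $\Phi_r$ has the same non-zero degree as $\Phi$, and has a zero in $\mathcal B$. If $\mathcal B$ is small, the resulting CMC sphere is close to $\gamma$, and it is embedded by Lemma \ref{lem:match}(iii). \hfill\qedsymbol

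\paragraph*{The one-ended hypersurfaces.} We prove (C). Far out in an end, the Christoffel symbols are $O(|x|^{-1-\alpha})$, $\cK=O(|x|^{-2-\alpha})$, and $V$ is close to $s>0$. So the Euclidean acceleration of $\gamma$ is $O(|x|^{-1-\alpha})$, and $|x|^2$ is eventually uniformly convex along $\gamma$. It follows that $|\gamma(t)|$ grows linearly and that the velocity converges. Let $\xi^*(t)$ be the components of $V\dot\gamma$ in a parallel frame. They converge as $t\to\infty$, and $|\xi^*(t)|\asymp\min(t,1)$.

Fix a small $\delta>0$. Consider a framed curve that starts within $\delta$ of the frame of $\gamma$ at a large time $T$. Suppose that its velocity, in the parallel frame, stays within $O(\delta)$ of $\dot\gamma(T)$. As long as $|x|\ge t/2$, its frame turns by $O(T^{-\alpha})$ in the Euclidean chart. So it moves outwards in a nearly constant direction, and $|x|\ge t/2$ persists for all time. Choose $T=T(\delta)\ge1/\delta$ so large that $\int_T^\infty(|\nabla S|+\cK)\le\delta/8$ along all such curves, including $\gamma$.

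Put $p_0=\gamma(0)$ and $t_k=kh$. For any $N$, consider the compact convex set of data $(\xi,m)$ with
\[
|m|\le C_2r^2,\qquad|\xi_k-\xi^*(t_k)|\le\delta\min(t_k,1)\,e^{A(\min(t_k,T)-T)},
\]
where $A$ is a large constant. Developing from $p_0$ with $\tau_ke_k=\xi_k$ gives an admissible configuration. We claim that, for small $r$ and all $N$, the continuous map
\[
(\xi_k,\ m)\longmapsto\Big(\xi_k+\sum_{j<k}\Lambda_j,\ \beta\Big)
\]
preserves this set.

The bound on $\beta$ is in Proposition \ref{prop:sol}. For $t_k\le T$, the framed centre $p_k$ lies within $C_T\delta A^{-1}e^{A(t_k-T)}+o(1)$ of the frame of $\gamma$ at time $t_k$. Here $C_T$ does not depend on $A$. For large $A$, the sum $-\sum_{j<k}h\nabla S(p_j)$ therefore differs from $\xi^*(t_k)$ by at most a quarter of the permitted amount. For $t_k>T$, the choice of $T$ shows that the difference grows by at most $\delta/4+o(1)$. Finally, \eqref{eq:bal} gives
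\[
\xi_k+\sum_{j<k}\Lambda_j=-\sum_{j<k}h\nabla S(p_j)+O(r)\min(t_k,1)
\]
uniformly in $N$, because $\sum h\,\cK(p_j)$ is bounded. This proves the claim.

By Brouwer's theorem there is a matched configuration with $\Lambda_0=\dots=\Lambda_{N-1}=0$. Now fix $r$ and let $N\to\infty$. The neck sizes are bounded below, and the estimate of Proposition \ref{prop:sol} does not depend on $N$. A subsequence therefore converges locally to a complete CMC hypersurface diffeomorphic to $\R^n$.

Its centres follow the simple curve $\gamma$ up to time $T$, and afterwards move outwards in a nearly constant direction. So it is proper, and it is embedded by Lemma \ref{lem:match}(iii). Letting $\delta\to0$ slowly as $r\to0$ proves (C). \hfill\qedsymbol

\subsection{Proof of the Corollary}

(i) If $\{S\ge s\}$ is disconnected, some component $\Omega$ of its complement has disconnected boundary. Then $\bar\Omega/\partial\Omega$ is not simply connected.

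In the other case, let $B$ be a closed embedded ball containing the maximum points in its interior. Choose a regular value $s<\max S$ with $\{S\ge s\}\subset\operatorname{int}B$. Let $\Omega$ be the component of $\{S<s\}$ containing $M\setminus B$. The map $\bar\Omega/\partial\Omega\to M/B\simeq M$ is onto on fundamental groups. In both cases (A) applies.

\medskip
(ii) Suppose that $S$ has a critical point $p$ at which the Hessian has eigenvalues $a_0>a_1\ge\dots\ge a_n>0$. This is an open condition on $g$.

It is also a dense condition. At a minimum of $S$, replace $g$ by $e^{2\varphi}g$, where $\varphi$ is a small homogeneous quartic in normal coordinates, cut off away from the point. This changes $S$ by $-2n\Delta\varphi+O(|x|^4)$. The Euclidean Laplacian maps quartics onto quadratics, so any small change of the Hessian can be achieved.

Replace $g$ by $\lambda^{-2}g$, and the function $S$ in \eqref{eq:sys} by $\lambda^{-2}(S-S(p))$. This only rescales the solutions. As $\lambda\to0$ these data converge smoothly to the Euclidean metric and the function $\frac12\sum a_ix_i^2$. The limit problem has the catenary $x_0=t$, $|t|\le1$, with $|\xi|=\frac{a_0}2(1-t^2)$.

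Let $y\in C^1[-1,1]$ be the displacement in a solution of the linearization of \eqref{eq:sys}. Its component $y_0$ is constant, and the end conditions give $\int a_0y_0=0$. The other components satisfy Legendre's equation
\[
\big((1-t^2)y_j'\big)'+\frac{2a_j}{a_0}\,y_j=0 .
\]
A non-zero bounded solution exists only if $2a_j/a_0=k(k+1)$ for an integer $k\ge0$. This is impossible because $0<2a_j/a_0<2$. So the catenary is non-degenerate.

By the implicit function theorem, $M$ contains a simple non-degenerate catenary. Part (B) gives a CMC sphere for each of at least $cH$ values of $N$. These spheres are distinct, because their $g_r$-areas are $(N+1)|\Sph^n|+O(r)$.

\medskip
(iii) Choose a regular value $s\in(0,\max S)$. Then $\{S\ge s\}$ is compact and non-empty. Let $\Omega$ be an unbounded component of its complement. Curves of least action from $\partial\Omega$ to a divergent sequence of points of $\Omega$ subconverge to a minimizing ray of $V^2g$. This ray is simple and leaves every compact set. The argument of Lemma \ref{lem:K} at its initial point shows that it is a catenary ray. Now apply (C). \hfill\qedsymbol

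\end{document}
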